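\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,fullpage}
\usepackage{cite,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sdp}{sdp}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PSD}[1]{\mathbb{S}^{#1}_+}
\newcommand{\CUT}{\mathrm{CUT}}
\newcommand{\vnorm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\title{\bf\large Semidefinite lower bounds for atomic norms\\ with applications to the cut polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
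\vspace{-0.3in}

\begin{abstract}
We develop a method for proving lower bounds on the size of semidefinite programs. We use it to show that every semidefinite description of the cut polytope on $n$ vertices has size $\Omega(2^{n/7}/n^2)$. The semidefinite extension complexity of this polytope is therefore $2^{\Theta(n)}$, which improves the bound $2^{\Omega(n^{2/13})}$ of Lee, Raghavendra and Steurer to the correct order in the exponent. The method also works in a fixed, sufficiently large dimension. There we show that approximating the quartic moment body, the multidimensional line spectral atomic norm, or the set of separable states to accuracy $\varepsilon$ requires size $\varepsilon^{-\Omega(1)}$. As a consequence, we obtain explicit $0/1$ polytopes in $\R^n$ whose linear and semidefinite extension complexities are both $2^{\Omega(n)}$.
\end{abstract}

\section{Introduction}

Many problems in estimation and combinatorial optimization reduce to optimizing over the convex hull of a set of simple objects, or \emph{atoms}~\cite{crpw}. The atoms may be sampled sinusoids, cuts of a graph, vectors of monomials, or product states of a quantum system. Sometimes the hull is the projection of a small semidefinite program (SDP), even though there are infinitely many atoms. This happens for rank-one matrices and for sinusoids in one variable. In other cases no small SDP is known, and one would like to prove that none exists.

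The standard test case is the cut polytope. Its linear programming descriptions have size $2^{\Theta(n)}$~\cite{fmptw,kw}. For semidefinite descriptions, Lee, Raghavendra and Steurer~\cite{lrs} proved the lower bound $2^{\Omega(n^{2/13})}$. Their result leaves room for an SDP of size $2^{\sqrt n}$, say, that solves every weighted maximum cut problem on $n$ vertices exactly. We close this gap by proving a bound exponential in $n$.

Our first step resembles an idea of Bhaskar, Tang and Recht~\cite{btr}. They study the hull of the sinusoids through its \emph{dual polynomials}, the linear functionals viewed as functions of the frequency. Dual polynomials have low degree, so Bernstein's inequality controls them between the points of a fine grid. It follows that gridded and continuous atoms define nearly the same norm. In~\cite{btr} this justifies replacing an SDP by a Lasso problem. We use a similar principle to prove a lower bound: a small SDP whose matrix variable depends smoothly on the atom cannot tell a fine grid from the continuum, so it cannot certify all the inequalities that hold only on the grid.

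An arbitrary SDP has no reason to depend smoothly on anything. Our second step creates the smoothness, by averaging the matrix variable over the level sets of a random linear form. For the cut polytope the form is a subset sum with exponentially large weights. Averaging then leaves, up to a very small error, a matrix polynomial of degree $O(n^2)$ on a grid with exponentially many points.

\subsection{Outline and summary of results}

For a convex set $K$, let $\sdp(K)$ be the least $m$ such that $K$ is an affine image of an affine slice of the cone $\PSD{m}$ of real positive semidefinite $m\times m$ matrices. No symmetry is assumed, and the coefficients may be arbitrary real numbers.

\paragraph*{Abstract lower bounds.} Section~\ref{sec:abstract} bounds the size of smooth positive semidefinite factorizations from below. One bound concerns inequalities that hold on a grid and fail between its points. The other concerns nonnegative polynomials that are not sums of squares.

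\paragraph*{The cut polytope.} In Section~\ref{sec:cut} we apply the first bound to
\[
\CUT_n=\conv\{\sigma\sigma^T:\sigma\in\{-1,1\}^n\}.
\]
The average of its vertices is the identity matrix $I$, and we measure approximation by dilating about this point.

\begin{theorem}\label{thm:cut}
There is an absolute constant $c>0$ such that for all $n\ge2$,
\[
\sdp(\CUT_n)\ \ge\ c\,\frac{2^{n/7}}{n^2}.
\]
More generally, let $0\le\varepsilon\le1$ and let $K$ be convex with
$\CUT_n\subseteq K\subseteq I+(1+\varepsilon)(\CUT_n-I)$. Then
$\sdp(K)\ge c\Lambda/\log^2(2\Lambda)$, where $\Lambda=\min\{2^{n/7},\varepsilon^{-1/2}\}$.
\end{theorem}

Since $\CUT_n$ has $2^{n-1}$ vertices, $\sdp(\CUT_n)\le2^{n-1}$. Thus $\sdp(\CUT_n)=2^{\Theta(n)}$.

\paragraph*{Atomic norms in fixed dimension.} Some convex semialgebraic sets have no exact semidefinite description~\cite{scheiderer,fawzi}. This would matter little in computation if they had approximations of size polylogarithmic in $1/\varepsilon$, as the disk does in linear programming~\cite{bn}. Section~\ref{sec:fixed} rules this out.

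\begin{theorem}\label{thm:fixed}
Let $\M$ be one of the following sets.
\begin{enumerate}
\item[(i)] The moment body $\conv\{(x^\alpha)_{|\alpha|\le4}:x\in[-1,1]^p\}$, with $p\ge15$.
\item[(ii)] The unit ball of the $p$-dimensional line spectral atomic norm,
\[
\conv\big\{(e^{i(\phi+\ip{j}{\omega})})_{j\in\{0,\dots,n-1\}^p}:\ \omega\in\R^p,\ \phi\in\R\big\},
\]
with $p\ge15$ and $n\ge9$.
\item[(iii)] The separable states $\conv\{\xi\xi^*\otimes\zeta\zeta^*:\xi,\zeta\in\C^p,\ \vnorm{\xi}_2=\vnorm{\zeta}_2=1\}$, with $p\ge16$.
\end{enumerate}
There is $c=c(\M)>0$ such that every convex set $K$ within Hausdorff distance $\varepsilon\in(0,1]$ of $\M$ satisfies
\[
\sdp(K)\ge c\,\varepsilon^{-1/120}.
\]
\end{theorem}

Gridding the atoms gives approximations of size $\varepsilon^{-O(1)}$. For these sets, then, no SDP improves on gridding by more than a change of exponent.

\paragraph*{Explicit $0/1$ polytopes.} Counting arguments show that some $0/1$ polytopes in $\R^n$ need size $2^{\Omega(n)}$~\cite{rothvoss,bdp}. The cut polytope does not provide an example, because its dimension is quadratic in $n$. Discretizing Theorem~\ref{thm:fixed} does.

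\begin{theorem}\label{thm:01}
There are sets $V_n\subseteq\{0,1\}^n$, with membership decidable in polynomial time, such that $\sdp(\conv V_n)=2^{\Omega(n)}$. There are also explicit graphs on $n$ vertices whose stable set polytopes need semidefinite size $2^{\Omega(n/\log n)}$.
\end{theorem}

A linear program with $m$ inequalities is a diagonal SDP of size $m$. Hence the first statement also improves the explicit bound $2^{\Omega(n/\log n)}$ that G\"o\"os, Jain and Watson~\cite{gjw} proved for linear programs.

\section{Abstract Lower Bounds with Dual Polynomials}\label{sec:abstract}

We write $\vnorm{\cdot}$ and $\vnorm{\cdot}_F$ for the operator and Frobenius norms. For $B\succeq0$ we often use $\vnorm{B}_F\le\Tr B$ and $|\Tr(XB)|\le\vnorm{X}\Tr B$.

\begin{definition}[Semidefinite Size]
A \emph{lift of size $m\ge1$} of a convex set $K$ is a representation $K=\pi(W\cap\PSD{m})$, where $W$ is an affine space of symmetric matrices and $\pi$ is an affine map. The least such $m$ is $\sdp(K)$, which is infinite if there is no lift.
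\end{definition}

This quantity does not increase under affine maps or under intersection with a hyperplane. Allowing Hermitian matrices changes it by a factor of at most two.

A lift factors all the valid inequalities of $K$ at once. We need this known fact~\cite{gpt,fmptw} together with a bound on the factors, in the spirit of~\cite{bdp}. A proof is in Appendix~\ref{app:factor}.

\begin{lemma}[Bounded Factorization]\label{lem:factor}
Let $\A$ be a finite nonempty subset of a convex set $K$, and let $m=\sdp(K)+1<\infty$. There are matrices $A_a\in\PSD{m}$ for $a\in\A$, and $B_h\in\PSD{m}$ for each affine function $h$ nonnegative on $K$, such that
\[
h(a)=\Tr(A_aB_h),\qquad \Tr A_a\le m,\qquad \Tr B_h\le\max_{a\in\A}h(a).
\]
\end{lemma}

The next lemma compares a grid with the continuum for matrix polynomials.

\begin{lemma}[Matrix Discretization]\label{lem:cross}
Let $L$ be a positive integer, and suppose $P(t)=\sum_{|j|\le d}P_je^{2\pi ijt/L}$ is a real symmetric $m\times m$ matrix for each real $t$. At most $2md$ integers $b\in\{0,\dots,L-1\}$ satisfy both $P(b)\succ0$ and $P(b+\frac12)\not\succeq0$.
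\end{lemma}

\begin{proof}
For each such $b$, the least eigenvalue of $P$ vanishes somewhere in $(b,b+\frac12)$, and so does $\det P$. If there is such a $b$, then $\det P$ is a nonzero trigonometric polynomial of degree at most $md$. It has at most $2md$ zeros in a period.
\end{proof}

For an integer $b$, the function $(z-b)(z-b-1)+\frac1{16}$ is positive on $\Z$ and negative at $b+\frac12$. A nearly bandlimited factorization of these functions must therefore leave the semidefinite cone for most values of $b$. To make this precise, for a function $G$ on $\Z_L=\Z/L\Z$ put
\[
\widehat G(j)=\frac1L\sum_{z=0}^{L-1}G(z)e^{-2\pi ijz/L},\qquad -L/2<j\le L/2 .
\]

\begin{proposition}\label{prop:grid}
Let $d\ge32$ be an integer and let $L\ge256d^4$ be even. Suppose $G:\Z_L\to\PSD{m}$ and $B_1,\dots,B_{L/2-2}\in\PSD{m}$ satisfy $\Tr G(z)\le m$, $\Tr B_b\le L^2$, and
\begin{align}
\Tr(G(z)B_b)&=(z-b)(z-b-1)+\tfrac1{16}\qquad\text{for }z=0,\dots,L/2,\label{eq:parabola}\\
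\sum_{|j|>d}\vnorm{\widehat G(j)}_F^2&\le3m^2L^{-6}.\label{eq:tail}
\end{align}
Then $m\ge L/(8d)$.
\end{proposition}

\begin{proof}
Assume $m<L/(8d)$, so in particular $m<L/256$. Let
\[
P(t)=\sum_{|j|\le d}\widehat G(j)e^{2\pi ijt/L},\qquad \eta=\frac1{18L^2}.
\]
The matrix $P(t)$ is real symmetric for real $t$. Call $z\in\Z_L$ \emph{bad} if $\vnorm{G(z)-P(z)}_F\ge\eta$. By Parseval's identity and \eqref{eq:tail}, the number of bad points is at most
\[
L\cdot3m^2L^{-6}\eta^{-2}=972\,L\,(m/L)^2<L/64 .
\]
Hence at least $L/2-2-L/16\ge L/4$ values $b\in\{1,\dots,L/2-2\}$ have no bad point among $b-1,b,b+1,b+2$. Fix such a $b$. Since $G(b)\succeq0$, we have $P(b)+\eta I\succ0$.

Consider the dual polynomial $g(t)=\Tr(P(t)B_b)$. Each $\widehat G(j)$ has operator norm at most $m$, so $|g(t)|\le(2d+1)mL^2\le\frac38L^3$ for all real $t$. Bernstein's inequality gives
\[
\sup_t|g^{(4)}(t)|\le\Big(\frac{2\pi d}{L}\Big)^4\cdot\frac38L^3\le\frac{585\,d^4}{L}.
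\]
Cubic interpolation at the four points gives, for some real $t_0$,
\[
g(b+\tfrac12)=\frac{-g(b-1)+9g(b)+9g(b+1)-g(b+2)}{16}+\frac3{128}\,g^{(4)}(t_0).
\]
The last term is at most $14d^4/L<\frac1{16}$ in absolute value. At the four points, $g$ differs from the right side of \eqref{eq:parabola} by at most $\eta L^2=\frac1{18}$. The interpolation rule is exact for that quadratic, whose value at $b+\frac12$ is $-\frac3{16}$. Therefore
\[
\Tr\big((P(b+\tfrac12)+\eta I)B_b\big)<-\frac3{16}+\frac{20}{16}\cdot\frac1{18}+\frac1{16}+\frac1{18}=0 .
\]
As $B_b\succeq0$, the matrix $P(b+\frac12)+\eta I$ is not positive semidefinite. Lemma~\ref{lem:cross}, applied to $P+\eta I$, now gives $L/4\le2md$. This contradicts our assumption.
\end{proof}

\noindent\emph{Example: The Gridded Parabola.} Some hypothesis like \eqref{eq:tail} is necessary. The functions in \eqref{eq:parabola} are valid inequalities for the polygon $\conv\{(z,z^2):z=0,\dots,L-1\}$, which has a linear lift of size $O(\log L)$~\cite{bfmp}. That lift folds the interval in half repeatedly, so its factors oscillate at every dyadic scale. The averaging in Section~\ref{sec:cut} removes such oscillations.

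\subsection{Continuous parameters}

When the atoms form a continuum, there are no gaps between grid points to exploit. We use instead a small copy of a polynomial that is not a sum of squares. Put
\[
\Omega=[-\tfrac12,\tfrac12]^r,\qquad\Omega_0=[-\tfrac14,\tfrac14]^r .
\]
The role of Lemma~\ref{lem:cross} is played by the following statement, proved in Appendix~\ref{app:chol}.

\begin{lemma}[Local Square Root]\label{lem:chol}
Let $Y\subset[-1,1]^r\setminus\{0\}$ be finite and nonempty. Let $P$ be a real symmetric $m\times m$ matrix polynomial on $\R^r$ of degree at most $d$, where $d\ge1$. Suppose $P\succ0$ on $\Omega$, and let $P=RR^T$ be its Cholesky factorization there. Then there are $b\in\Omega_0$ and
\[
\rho\ge\frac{c(r,Y)}{m^3d\log(2md)}
\]
such that for each $y\in Y$, the function $t\mapsto R(b+ty)$ extends holomorphically to a neighborhood of the disk $|t|\le\rho$, and $\vnorm{R(b+ty)}_F\le2\vnorm{R(b)}_F$ on that disk.
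\end{lemma}

\begin{proposition}\label{prop:cont}
Fix a real quartic polynomial $q$ on $\R^r$ that is not a sum of squares of polynomials, a constant $C_0\ge1$, and an integer $J\ge2$. Let $P$ be as in Lemma~\ref{lem:chol}, with $\Tr P\le C_0m$ on $\Omega$, and let $0<\varepsilon\le1/m$. Suppose that for each $s\in(0,1]$ and $b\in\Omega_0$ there is $B\in\PSD{m}$ with $\Tr B\le C_0$ and
\begin{equation}\label{eq:approx}
\Big|\Tr(P(z)B)-s^4q\Big(\frac{z-b}{s}\Big)\Big|\le C_0\varepsilon\qquad\text{for all }z\in\Omega .
\end{equation}
Then
\[
m^3d\log(2md)\ge c(q,C_0,J)\,\varepsilon^{-\frac14+\frac1{J+1}} .
\]
\end{proposition}

\begin{proof}
Constants in this proof depend only on $q,C_0,J$. Choose a finite set $Y\subset[-1,1]^r\setminus\{0\}$ on which no nonzero polynomial of degree at most $2J$ vanishes identically. The sums of squares of polynomials of degree at most $J$ form a closed cone~\cite{bpt}, which does not contain $q$. So there is $\delta>0$ such that every member $g$ of this cone satisfies
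\begin{equation}\label{eq:delta}
\max_{y\in Y}|q(y)-g(y)|\ge\delta .
\end{equation}
Set $s=(2C_0\varepsilon/\delta)^{1/4}$. We may assume $s\le\frac14$, since otherwise $\varepsilon$ is bounded below and the claim is trivial.

Take $b$ and $\rho$ from Lemma~\ref{lem:chol}, and then take $B$ for this pair $s,b$. Define
\[
\Phi(y)=s^{-2}B^{1/2}R(b+sy),\qquad y\in[-1,1]^r .
\]
By \eqref{eq:approx}, $\vnorm{\Phi(y)}_F^2$ is within $\delta/2$ of $q(y)$. The function $\Phi$ is smooth near $0$. Let $T$ be its Taylor polynomial of degree $J$ there. Applying \eqref{eq:delta} to $g=\vnorm{T}_F^2$, we find $y\in Y$ at which $\vnorm{T(y)}_F^2$ and $\vnorm{\Phi(y)}_F^2$ differ by at least $\delta/2$. Since $\vnorm{\Phi(y)}_F$ is bounded by a constant,
\begin{equation}\label{eq:far}
\vnorm{\Phi(y)-T(y)}_F\ge c .
\end{equation}

On the disk $|t|\le\rho/s$, the function $t\mapsto\Phi(ty)$ is holomorphic and has Frobenius norm at most $2C_0\sqrt m/s^2$. If $s\le\rho/2$, Cauchy's estimates give
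\[
\vnorm{\Phi(y)-T(y)}_F\le\frac{4C_0\sqrt m}{s^2}\Big(\frac s\rho\Big)^{J+1}\le\frac C\varepsilon\Big(\frac s\rho\Big)^{J+1},
\]
where we used $m\le1/\varepsilon$. With \eqref{eq:far}, this yields $s/\rho\ge c\,\varepsilon^{1/(J+1)}$. The same inequality is immediate if $s>\rho/2$. Substituting the value of $s$ and the lower bound on $\rho$ completes the proof.
\end{proof}

\section{Application to the Cut Polytope}\label{sec:cut}

We now show that any lift of $\CUT_n$ produces the data of Proposition~\ref{prop:grid}. Let $K$, $\varepsilon$ and $\Lambda$ be as in Theorem~\ref{thm:cut}, and put $m=\sdp(K)+1$. We may assume that $m$ is finite. By decreasing $c$, we may also assume that $\Lambda$ exceeds any given absolute constant. Set
\begin{equation}\label{eq:params}
\ell=\lfloor\log_2\Lambda\rfloor-2,\qquad L=2^\ell,\qquad k=6\ell,\qquad d=2k^2,\qquad N=\Big\lfloor\frac L{2k}\Big\rfloor .
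\end{equation}
Then $k+\ell<n$ and $\varepsilon L^2\le\frac1{16}$. For large $\Lambda$ we also have $d\ge32$, $L\ge256d^4$ and $N\ge L/(4k)$.

\subsection{Choosing the inequalities}

Given $\sigma\in\{-1,1\}^n$, define bits $y_i=(1-\sigma_i\sigma_n)/2$ for $1\le i\le k+\ell$. Since $\sigma_n^2=1$, every quadratic polynomial in these bits is an affine function of $\sigma\sigma^T$. Let $x\in\{0,1\}^k$ consist of the first $k$ bits. Let $v\in\{0,\dots,L-1\}$ be the integer whose binary digits are the other $\ell$ bits. For each pair $(x,v)$, fix one vertex $a(x,v)$ of $\CUT_n$ that gives rise to it.

For $\theta\in\{0,\dots,N-1\}^k$ and $b\in\{1,\dots,L/2-2\}$, there is thus an affine function $h_{\theta,b}$ with
\[
h_{\theta,b}(\sigma\sigma^T)=w(w-1),\qquad w=v-\ip{\theta}{x}-b .
\]
We have $0\le\ip{\theta}{x}<L/2$, so $w$ is an integer with $|w|\le L-2$. Hence $0\le h_{\theta,b}\le L^2-1$ on $\CUT_n$. For $X\in\CUT_n$,
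\[
h_{\theta,b}\big(I+(1+\varepsilon)(X-I)\big)=(1+\varepsilon)h_{\theta,b}(X)-\varepsilon h_{\theta,b}(I)\ge-\tfrac1{16}.
\]
So $h_{\theta,b}+\frac1{16}$ is nonnegative on $K$. Lemma~\ref{lem:factor}, applied to the points $a(x,v)$, gives matrices $A(x,v)$ and $B_{\theta,b}$ in $\PSD{m}$ such that
\begin{equation}\label{eq:cutfactor}
\Tr\big(A(x,v)B_{\theta,b}\big)=w(w-1)+\tfrac1{16},\qquad\Tr A(x,v)\le m,\qquad\Tr B_{\theta,b}\le L^2 .
\end{equation}
The matrices $A(x,v)$ do not depend on $\theta$, so we are free to choose $\theta$ after seeing them.

\subsection{Averaging over subset sums}

Read the second argument of $A$ modulo $L$. With $x$ uniform on $\{0,1\}^k$, define
\[
G_\theta(z)=\E_x\,A\big(x,\ z+\ip{\theta}{x}\big),\qquad z\in\Z_L .
\]
Then $G_\theta(z)\succeq0$ and $\Tr G_\theta(z)\le m$. For $0\le z\le L/2$ no reduction modulo $L$ occurs, and every term of the average has $w=z-b$. By \eqref{eq:cutfactor}, the function $G_\theta$ and the matrices $B_{\theta,b}$ satisfy \eqref{eq:parabola}. It remains to find weights for which \eqref{eq:tail} holds.

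\begin{lemma}[Discrete Smoothing]\label{lem:smooth}
If $\theta$ is uniform on $\{0,\dots,N-1\}^k$, then
\[
\E_\theta\sum_{|j|>d}\vnorm{\widehat{G_\theta}(j)}_F^2\le e\,2^{-k}m^2 .
\]
\end{lemma}

\begin{proof}
Let $\widehat A(x,j)$ be the Fourier coefficient of $A(x,\cdot)$ at frequency $j$. Then
\[
\widehat{G_\theta}(j)=2^{-k}\sum_x\widehat A(x,j)\,e^{2\pi ij\ip{\theta}{x}/L}.
\]
Put $\varphi_j=\E\,e^{2\pi ij\theta_1/L}$, and let $T_j$ be the $2\times2$ matrix with entries $T_j(\mu,\nu)=\E\,e^{2\pi ij\theta_1(\mu-\nu)/L}$ for $\mu,\nu\in\{0,1\}$. It is Hermitian, with eigenvalues $1\pm|\varphi_j|$. The coordinates of $\theta$ are independent, so
\begin{align*}
\E_\theta\vnorm{\widehat{G_\theta}(j)}_F^2
&=4^{-k}\sum_{x,x'}T_j^{\otimes k}(x,x')\,\Tr\big(\widehat A(x,j)\widehat A(x',j)^*\big)\\
&\le\Big(\frac{1+|\varphi_j|}2\Big)^k\,\E_x\vnorm{\widehat A(x,j)}_F^2 .
\end{align*}
The inequality applies $\vnorm{T_j^{\otimes k}}=(1+|\varphi_j|)^k$ to each matrix entry of $\widehat A(\cdot,j)$.

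For $d<|j|\le L/2$, summing a geometric series gives
\[
|\varphi_j|\le\frac1{N|\sin(\pi j/L)|}\le\frac L{2N|j|}\le\frac{2k}{d}=\frac1k .
\]
The factor in front is then at most $e\,2^{-k}$. Finally, Parseval's identity and $\vnorm{A(x,v)}_F\le m$ give $\sum_j\vnorm{\widehat A(x,j)}_F^2\le m^2$ for every $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Since $2^{-k}=L^{-6}$, Lemma~\ref{lem:smooth} provides $\theta$ for which $G_\theta$ satisfies \eqref{eq:tail}. By Proposition~\ref{prop:grid} and \eqref{eq:params},
\[
\sdp(K)+1\ge\frac L{8d}=\frac{2^\ell}{576\,\ell^2}.
\]
As $2^\ell\ge\Lambda/8$, this proves the general statement. The case $\varepsilon=0$ is the bound for $\CUT_n$.
\end{proof}

\noindent\emph{Example: Sign Matrices.} The atoms $\sigma\tau^T$ with $\sigma,\tau\in\{-1,1\}^n$ define an atomic norm whose unit ball is the Bell correlation polytope. The face of this ball on which the trace equals $n$ is $\CUT_n$. So this norm also requires semidefinite size $\Omega(2^{n/7}/n^2)$.

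\section{Application to Atomic Norms in Fixed Dimension}\label{sec:fixed}

The proof of Theorem~\ref{thm:fixed} has the same two steps, with real linear maps in place of subset sums. Constants in this section depend only on $\M$.

\subsection{Choosing the inequalities}

Let $r\in\{3,4\}$ and $D=r+9$. Write points of the cube $Q=[-1,1]^{D+r}$ as $x=(u,v)$, with $u\in\R^D$ and $v\in\R^r$. Given a nonnegative quartic $q$ on $\R^r$, define
\[
f_{s,\Theta,b}(x)=s^4q\Big(\frac{v-\Theta u-b}{s}\Big),\qquad
s\in(0,1],\quad\Theta\in\big[-\tfrac1{2D},\tfrac1{2D}\big]^{r\times D},\quad b\in\Omega_0 .
\]
These are nonnegative polynomials in $x$ of degree at most four, with uniformly bounded coefficients.

\begin{lemma}\label{lem:embed}
For each $\M$ in Theorem~\ref{thm:fixed}, there are $r\in\{3,4\}$, a nonnegative quartic $q$ on $\R^r$ that is not a sum of squares, and continuous maps $a:Q\to\M$ and $w:Q\to[1,256]$ with the following property. For every $(s,\Theta,b)$ there is an affine function $h_{s,\Theta,b}$, nonnegative on $\M$, such that
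\[
f_{s,\Theta,b}(x)=w(x)\,h_{s,\Theta,b}(a(x))\qquad\text{for all }x\in Q .
\]
The coefficients of these affine functions are uniformly bounded.
\end{lemma}

\begin{proof}
We omit the subscripts. In cases (i) and (ii), take $r=3$, so that $D+r=15$, and take $w=1$. Let
\[
q(y)=1+y_1^2y_2^2+y_2^2y_3^2+y_3^2y_1^2-4y_1y_2y_3 ,
\]
which is nonnegative and not a sum of squares~\cite{choilam}.

(i) Pad $x$ with zeros to length $p$ and let $a(x)$ be its vector of monomials. The coefficients of $f$ define $h$.

(ii) Let $F$ be a common upper bound on $Q$ for all the functions $f$. The trigonometric polynomial $g(\omega)=1-f(\cos\omega_1,\dots,\cos\omega_{15})/F$ takes values in $[0,1]$ and has frequencies in $\{-4,\dots,4\}^p$. Write
\[
e^{4i(\omega_1+\dots+\omega_p)}g(\omega)=\sum_{j\in\{0,\dots,8\}^p}c_je^{i\ip{j}{\omega}} .
\]
This dual polynomial has modulus at most one. So $|c_j|\le1$, and $h(X)=F(1-\operatorname{Re}\sum_jc_jX_j)$ is nonnegative on $\M$. Let $a(x)$ be the atom with $\omega_l=\arccos x_l$ for $l\le15$, with $\omega_l=0$ for $l>15$, and with $\phi=-4\sum_l\omega_l$. Then $h(a(x))=f(x)$.

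(iii) Take $r=4$ and $D=13$. For $\alpha,\beta\in\C^3$, with indices read modulo $3$, let
\[
H(\alpha,\beta)=2\sum_{l=1}^3|\alpha_l|^2\big(|\beta_l|^2+|\beta_{l+1}|^2\big)-\Big|\sum_{l=1}^3\alpha_l\beta_l\Big|^2 .
\]
Choi~\cite{choi} proved that on real vectors $H$ is nonnegative and is not a sum of squares of bilinear forms. By the triangle inequality, $H$ is also nonnegative on complex vectors. Put $q(y)=H((1,y_1,y_2),(1,y_3,y_4))$. If $q$ were a sum of squares, each squared polynomial would have degree at most one in $(y_1,y_2)$ and at most one in $(y_3,y_4)$. Homogenizing would contradict Choi's theorem.

Let $\xi=(1,u,v_1,v_2)$ and $\zeta=(1,u,v_3,v_4)$, viewed in $\R^{16}\subseteq\C^p$. Set
\[
w(x)=\vnorm{\xi}_2^2\vnorm{\zeta}_2^2,\qquad a(x)=\xi\xi^*\otimes\zeta\zeta^*/w(x).
\]
With $z=v-\Theta u-b$, there are $3\times p$ matrices $U,V$, bounded and independent of $x$, such that $U\xi=(s,z_1,z_2)$ and $V\zeta=(s,z_3,z_4)$. Write $H(\alpha,\beta)=(\alpha\otimes\beta)^*Z(\alpha\otimes\beta)$ with $Z$ Hermitian. The function $h(X)=\Tr\big(X(U\otimes V)^*Z(U\otimes V)\big)$ is nonnegative on product states, and $w(x)h(a(x))=H(U\xi,V\zeta)=f(x)$.
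\end{proof}

\subsection{Averaging over affine subspaces}

The continuous counterpart of Lemma~\ref{lem:smooth} is proved in Appendix~\ref{app:smooth}.

\begin{lemma}[Continuous Smoothing]\label{lem:csmooth}
Let $A:Q\to\PSD{m}$ be measurable with $\Tr A\le\mu$. There are $\Theta\in[-\frac1{2D},\frac1{2D}]^{r\times D}$ and a continuous function $G:\Omega\to\PSD{m}$ such that
\[
G(z)=2^{-D}\int_{[-1,1]^D}A(u,z+\Theta u)\,du\qquad\text{for almost every }z\in\Omega .
\]
Moreover, for each integer $d\ge1$ there is a real symmetric matrix polynomial $P_0$ of degree at most $6d$ with $\sup_\Omega\vnorm{G-P_0}_F\le C\mu d^{-9/2}$. The constant $C$ is absolute.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Put $m=\sdp(K)+1$. We may assume $m\le1/\varepsilon$. For a suitable constant $C_1$, all the functions $h_{s,\Theta,b}+C_1\varepsilon$ are nonnegative and uniformly bounded on $K$. Partition $Q$ into finitely many boxes on each of which $a$ varies by at most $\varepsilon$. Choose $\kappa:Q\to K$, constant on each box, with $\kappa(x)$ within $3\varepsilon$ of $a(x)$. Apply Lemma~\ref{lem:factor} to the finite set $\kappa(Q)$ and put $A(x)=w(x)A_{\kappa(x)}$. By Lemma~\ref{lem:embed}, we obtain
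\[
\big|\Tr(A(x)B_{s,\Theta,b})-f_{s,\Theta,b}(x)\big|\le C\varepsilon,\qquad\Tr A(x)\le256m,\qquad\Tr B_{s,\Theta,b}\le C .
\]

Take $\Theta$ and $G$ from Lemma~\ref{lem:csmooth}. The value $f_{s,\Theta,b}(u,z+\Theta u)$ does not depend on $u$. Averaging over $u$ and using the continuity of $G$, we get $\Tr G\le256m$ on $\Omega$ and
\[
\Big|\Tr(G(z)B_{s,\Theta,b})-s^4q\Big(\frac{z-b}s\Big)\Big|\le C\varepsilon\qquad\text{for all }z\in\Omega\text{ and all }s,b .
\]
Lemma~\ref{lem:csmooth} also gives $P_0$, of degree at most $C(m/\varepsilon)^{2/9}$, with $\sup_\Omega\vnorm{G-P_0}_F\le\varepsilon$. The polynomial $P=P_0+2\varepsilon I$ is positive definite on $\Omega$, and $\vnorm{P-G}\le3\varepsilon$ there. It therefore satisfies the hypotheses of Proposition~\ref{prop:cont}, and
\[
m^3(m/\varepsilon)^{2/9}\log(2/\varepsilon)\ge c\,\varepsilon^{-\frac14+\frac1{J+1}} .
\]
Equivalently, $m^{29/9}\ge c\,\varepsilon^{-\frac1{36}+\frac1{J+1}}/\log(2/\varepsilon)$. For $J=2000$ we have $\frac9{29}\big(\frac1{36}-\frac1{J+1}\big)>\frac1{120}$, and the theorem follows.
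\end{proof}

\subsection{Discretization and $0/1$ polytopes}

\begin{proof}[Proof of Theorem~\ref{thm:01}]
For $x\in\{0,\dots,2^k-1\}^{15}$, write each integer $x^\alpha$ with $|\alpha|\le4$ in binary using $4k$ digits, and concatenate the results. This defines a set $V_n\subseteq\{0,1\}^n$ with $n=4k\binom{19}{4}$. Membership is tested by reading off $x$ and multiplying. Other values of $n$ are handled by padding with zeros.

The integers $x^\alpha$ are linear functions of their digits. Hence an affine map sends $\conv V_n$ onto the convex hull of the vectors $(y^\alpha)_{|\alpha|\le4}$, where $y=2^{1-k}x-(1,\dots,1)$ runs over a grid in $[-1,1]^{15}$. This hull is within Hausdorff distance $O(2^{-k})$ of the moment body. Theorem~\ref{thm:fixed}(i) gives $\sdp(\conv V_n)\ge c\,2^{k/120}=2^{\Omega(n)}$.

For the second statement we use the graph construction of~\cite{fglss}. Multiplication of $k$-bit integers has Boolean circuits of size $O(k\log k)$~\cite{hvdh}. So a circuit of fan-in two with $g=O(k\log k)$ gates, inputs included, computes the element of $V_n$ from the digits of $x$. For each gate, create one vertex for every assignment of values to the gate and its predecessors that obeys the gate's rule. Join two vertices if they assign different values to some gate. The graph has at most $4g$ vertices.

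The vertices belonging to one gate form a clique. Stable sets therefore have at most $g$ elements, and those with exactly $g$ elements correspond to the computations of the circuit. They span a face of the stable set polytope. On this face the value of each gate is a linear function, so the face maps linearly onto $\conv V_n$. The stable set polytope thus has semidefinite size $2^{\Omega(k)}$, with $O(k\log k)$ vertices in the graph. Adding isolated vertices gives graphs of every large order.
\end{proof}

\section{Related Work}

Yannakakis~\cite{yannakakis} related linear lifts to nonnegative factorizations, and the semidefinite version is due to~\cite{gpt,fmptw}. Fiorini, Massar, Pokutta, Tiwary and de Wolf~\cite{fmptw} proved the exponential bound for linear lifts of the cut polytope, and Kaibel and Weltge~\cite{kw} gave a short proof. For semidefinite lifts, Fawzi, Saunderson and Parrilo~\cite{fsp} proved an exponential bound under an equivariance assumption.

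The closest result to Theorem~\ref{thm:cut} that we know is that of Lee, Raghavendra and Steurer~\cite{lrs}. They approximate a factorization by low-degree squares through quantum entropy maximization, and then apply Grigoriev's lower bound for knapsack~\cite{grigoriev}. Lee, Prakash, de Wolf and Yuen~\cite{lpwy} showed that the degree bound entering that argument cannot be improved. Our use of a quadratic that is nonnegative on integers and negative at a half-integer comes from this line of work. We differ in taking exponentially large weights. This makes the grid so fine that we can afford the factor $m$ in the degree of a determinant, and Theorem~\ref{thm:cut} needs no low-degree square root.

The smoothing estimates have well-known relatives. Lemma~\ref{lem:smooth} is a second moment calculation of the kind used for subset sum hashing~\cite{in}. Integer linear forms with large weights also underlie the discrepancy bounds in~\cite{ghr,hhl}. The Fourier estimate behind Lemma~\ref{lem:csmooth} is the classical one showing that almost every projection of a square-integrable function gains derivatives~\cite{falconer,ps}. Rescaling semidefinite factorizations to bound their norms is due to Bri\"et, Dadush and Pokutta~\cite{bdp}. Our normalization uses the determinant maximization of Kiefer and Wolfowitz~\cite{kiefer}.

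Scheiderer~\cite{scheiderer} disproved the Helton--Nie conjecture by showing that moment bodies of suitable dimension and degree have no finite lift. Fawzi~\cite{fawzi} proved the analogous result for separable states. Their proofs place a polynomial that is not a sum of squares at a point where the lift is smooth. A similar localization appears in Reznick's theorem on uniform denominators~\cite{reznick}. Proposition~\ref{prop:cont} follows this strategy. Those arguments give no bound on the size of the smooth neighborhood, and Lemmas~\ref{lem:chol} and~\ref{lem:csmooth} supply a polynomial one. Harrow, Natarajan and Wu~\cite{hnw} proved size lower bounds for approximating separable states in a different regime, where the dimension grows.

Sharp convergence rates have recently been found for the sum-of-squares hierarchy. In the worst case, accuracy $\varepsilon$ requires degree of order $\varepsilon^{-1/4}$ on spheres~\cite{bgh} and tori~\cite{zg} of large enough dimension. The same scale $\varepsilon^{1/4}$ appears in Proposition~\ref{prop:cont}. Those lower bounds concern one family of SDPs, whereas Theorem~\ref{thm:fixed} applies to all SDPs, with a smaller exponent.

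\section{Conclusion and Future Work}

Dual polynomials of low degree behave almost identically on a fine grid and on the continuum. After averaging along a random linear form, the matrix variable of any small SDP is close to a polynomial of low degree. Together, these facts determine the semidefinite size of the cut polytope up to a constant in the exponent. Our arguments leave several questions unanswered.

\paragraph{The Base of the Exponential} Theorem~\ref{thm:cut} places the growth rate of $\sdp(\CUT_n)$ between $2^{1/7}$ and $2$. We bound operator norms by Frobenius norms in Proposition~\ref{prop:grid}, and we do not expect $2^{1/7}$ to be sharp.

\paragraph{Coarse Approximations} Theorem~\ref{thm:cut} is exponential only when $\varepsilon$ is exponentially small. It gives nothing for constant approximation ratios, and so does not improve the results of~\cite{lrs} in that regime.

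\paragraph{Small Dimensions} Theorem~\ref{thm:fixed} needs enough variables to average over. It does not decide whether the line spectral atomic norm in two or three dimensions has approximations of size polylogarithmic in $1/\varepsilon$. Nor does it decide whether the best exponent of $1/\varepsilon$ grows with the dimension, as it does for gridding.

\appendix

\section{Bounded Factorizations}\label{app:factor}

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
Write $K=\pi(W\cap\PSD{m-1})$ and choose a feasible matrix $X_0$ of largest rank. The range of each feasible $X$ lies in the range of $X_0$, since otherwise $(X+X_0)/2$ would have larger rank. Restricting to this range, we may assume that $W$ contains a positive definite matrix. (If $X_0=0$, then $K$ is a point and the lemma is trivial.)

Let $h$ be affine and nonnegative on $K$, and put $\gamma_h=\inf_Kh\ge0$. The problem of minimizing $h\circ\pi$ over the lift is strictly feasible, so its dual has the same value and attains it. That is, there is $Z_h\succeq0$ with
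\[
h(\pi(X))=\Tr(XZ_h)+\gamma_h\qquad\text{for all }X\in W .
\]
For $a\in\A$, choose a feasible $X_a$ with $\pi(X_a)=a$. The block matrices $A_a=X_a\oplus1$ and $B_h=Z_h\oplus\gamma_h$ satisfy $h(a)=\Tr(A_aB_h)$.

Compress all these matrices to the range of $\sum_aA_a$, which has some dimension $m'\le m$. This preserves positivity and the traces $\Tr(A_aB_h)$. Let $S=\sum_a\lambda_aA_a$ maximize the determinant among convex combinations of the $A_a$. Then $S\succ0$, and for each $a$,
\[
0\ge\frac{d}{dt}\Big|_{t=0}\log\det\big((1-t)S+tA_a\big)=\Tr(S^{-1}A_a)-m' .
\]
Replace $A_a$ by $S^{-1/2}A_aS^{-1/2}$ and $B_h$ by $S^{1/2}B_hS^{1/2}$. The first matrix has trace at most $m'$. The second has trace $\sum_a\lambda_ah(a)\le\max_ah(a)$. Padding with zeros restores the size $m$.
\end{proof}

\section{Local Square Roots}\label{app:chol}

\begin{proof}[Proof of Lemma~\ref{lem:chol}]
Constants here depend only on $r$ and $Y$. For $i\ge j$, let $M_{ij}$ be the minor of $P$ with rows $1,\dots,j-1,i$ and columns $1,\dots,j$. Put $\Delta_j=M_{jj}$ and $\Delta_0=1$. The lower triangular Cholesky factor has entries
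\begin{equation}\label{eq:chol}
R_{ij}=\frac{M_{ij}}{\sqrt{\Delta_{j-1}\Delta_j}},\qquad i\ge j .
\end{equation}
Let $\mathcal G$ be the set of the $M_{ij}$ that are not identically zero. It contains $\Delta_1,\dots,\Delta_m$ and has at most $m^2$ elements, each of degree at most $md$.

For $g\in\mathcal G$, $y\in Y$ and $g(b)\ne0$, define
\[
S_{g,y}(b)=\sum_l\frac1{|t_l|},
\]
where the $t_l$ are the complex roots of $t\mapsto g(b+ty)$, counted with multiplicity. Put $S_{g,y}(b)=\infty$ on the null set where $g(b)=0$. We claim that for $\lambda\ge2$,
\begin{equation}\label{eq:weak}
\operatorname{vol}\{b\in\Omega_0:S_{g,y}(b)>\lambda\}\le C\,md\,\frac{\log\lambda}\lambda .
\end{equation}

Consider a line $b_0+\tau y$ on which $g$ is not identically zero. It meets $\Omega_0$ for $\tau$ in an interval $\mathcal I$ of bounded length. If $\tau_l$ are the complex roots of $g$ along this line, then $S_{g,y}(b_0+\tau y)=\sum_l|\tau-\tau_l|^{-1}$. Remove from $\mathcal I$ the points within $1/\lambda$ of some $\operatorname{Re}\tau_l$. They have measure at most $2md/\lambda$. On the rest of $\mathcal I$, the integral of $S_{g,y}$ is at most $md(2\log\lambda+|\mathcal I|)$. Markov's inequality gives the desired bound on this line, and Fubini's theorem gives \eqref{eq:weak}.

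Take $\lambda=C'm^3d\log(2md)$ with $C'$ large. By \eqref{eq:weak}, the exceptional sets for the at most $m^2|Y|$ pairs $(g,y)$ do not cover $\Omega_0$. Choose $b$ outside all of them and put $\rho=1/(4\lambda)$. For complex $t$ with $|t|\le\rho$,
\[
\Big|\frac{g(b+ty)}{g(b)}-1\Big|=\Big|\prod_l\Big(1-\frac t{t_l}\Big)-1\Big|\le e^{1/4}-1<\frac13 .
\]
In particular, each ratio $\Delta_j(b+ty)/\Delta_j(b)$ has a holomorphic principal square root near this disk, of modulus at least $\sqrt{2/3}$. Formula \eqref{eq:chol} therefore extends $R(b+ty)$ holomorphically, and
\[
|R_{ij}(b+ty)|\le\frac{4/3}{2/3}\,|R_{ij}(b)|=2|R_{ij}(b)| .
\]
Entries whose minor is identically zero remain zero. Squaring and summing over $i,j$ finishes the proof.
\end{proof}

\section{Smoothing by Random Projections}\label{app:smooth}

\begin{proof}[Proof of Lemma~\ref{lem:csmooth}]
Extend $A$ by zero outside $Q$, and define $G_\Theta(z)=2^{-D}\int A(u,z+\Theta u)\,du$ for $z\in\R^r$. If $z\in\Omega$ and $u\in[-1,1]^D$, then $(u,z+\Theta u)\in Q$, so on $\Omega$ this is the average in the statement. With the convention $\widehat G(\xi)=\int G(z)e^{-i\ip{\xi}{z}}dz$, a change of variables gives
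\[
\widehat{G_\Theta}(\xi)=2^{-D}\widehat A(-\Theta^T\xi,\ \xi).
\]

Let the entries of $\Theta$ be independent and uniform on $[-\frac1{2D},\frac1{2D}]$. For $\xi\ne0$, the $D$ coordinates of $\Theta^T\xi$ are independent. Each is a sum of independent terms, one of which is uniform on an interval of length $\vnorm{\xi}_\infty/D$. Hence $\Theta^T\xi$ has a density bounded by $(D/\vnorm{\xi}_\infty)^D$. By Plancherel's theorem,
\[
\E_\Theta\int\vnorm{\xi}_2^D\,\vnorm{\widehat{G_\Theta}(\xi)}_F^2\,d\xi\le C\iint\vnorm{\widehat A(\eta,\xi)}_F^2\,d\eta\,d\xi\le C\mu^2 .
\]
Fix $\Theta$ for which the integral on the left is at most $C\mu^2$. Since $D-r=9$, the Cauchy--Schwarz inequality gives, for every $d\ge1$,
\begin{equation}\label{eq:ctail}
\int_{\vnorm{\xi}_2>d}\vnorm{\widehat{G_\Theta}(\xi)}_F\,d\xi\le C\mu\Big(\int_{\vnorm{\xi}_2>d}\vnorm{\xi}_2^{-D}\,d\xi\Big)^{1/2}\le C\mu d^{-9/2}.
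\end{equation}
Also $\vnorm{\widehat{G_\Theta}}_F\le C\mu$ pointwise, so $\int\vnorm{\widehat{G_\Theta}}_F\le C\mu$. The inverse transform
\[
G(z)=(2\pi)^{-r}\int\widehat{G_\Theta}(\xi)\,e^{i\ip{\xi}{z}}\,d\xi
\]
is continuous and equals $G_\Theta$ almost everywhere. In particular it is positive semidefinite everywhere.

To define $P_0$, restrict this integral to $\vnorm{\xi}_2\le d$ and replace the exponential by its Taylor polynomial of degree $6d-1$. The result is symmetric, and it is real because $\widehat{G_\Theta}(-\xi)$ is the complex conjugate of $\widehat{G_\Theta}(\xi)$. For $z\in\Omega$ we have $\vnorm{z}_2\le1$, as $r\le4$. So $|\ip{\xi}{z}|\le d$, and the Taylor remainder is at most $d^{6d}/(6d)!\le(e/6)^{6d}$. Together with \eqref{eq:ctail}, this gives $\sup_\Omega\vnorm{G-P_0}_F\le C\mu d^{-9/2}$.
\end{proof}

\end{document}
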